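\documentclass[11pt,letterpaper]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Aff}{\mathbf{Aff}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\tin}{\mathsf{in}}
\newcommand{\tout}{\mathsf{out}}
\newcommand{\tp}{\mathrm{pers}}

\title{Tracking Clusters in Dynamic Data at All Scales:\\ A Polynomial Lower Bound via Covering Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
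Consider a network with $n$ vertices and $m$ edges whose weights are affine functions of time. At one connectivity scale, its clusters are recorded by a \emph{formigram} with at most $m$ critical times. At all scales together, they are recorded by the minimum spanning tree. How often this tree can change is the \emph{parametric minimum spanning tree problem}, which goes back to Gusfield in 1979. The best bounds previously known to us are $O(mn^{1/3})$, due to Dey, and $\Omega(m\log n)$, due to Eppstein.

We prove that the tree can change $\Omega(mn^{1/24})$ times, for every edge density. Hence no near-linear upper bound exists. As a consequence, there are $n$ points moving with constant velocities in $\R^{2n}$ whose formigrams each have $O(n^2)$ critical times, while their $0$-th persistence vineyard has $\Omega(n^{2+1/24})$ corners.

Our examples are finite pieces of $\Z^2$-covers of series-parallel graphs. These graphs are built by a recursion that multiplies their size by $45$ and the number of events by $82$.
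\end{abstract}

\tableofcontents

\section{Introduction}

Flocks, swarms and mobile devices form groups that merge and disband over time. A basic question about any summary of this behavior is how large it can be. Building on the trajectory grouping structure of Buchin et al.\ \cite{buchin}, Kim and M\'emoli \cite{km} encode the groups of a dynamic graph in a \emph{formigram}, a time-varying partition. To apply their pipeline to weighted or metric data, one first fixes a connectivity scale $\delta$. If the weights are affine in time, each edge passes the value $\delta$ at most once, so the formigram has at most as many critical times as there are edges.

There is rarely a canonical choice of $\delta$, and several summaries therefore use all scales together. Examples are vineyards \cite{cem,munch}, crocker plots \cite{topaz,xian}, and the spatiotemporal Betti-$0$ function \cite{km2}. At each instant, the clusters at all scales are generated by a minimum spanning tree (MST) \cite{gower}. The corners of the $0$-th vineyard occur exactly where this tree exchanges one edge for another.

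The number of exchanges is a classical quantity. For $n$ vertices and $m$ edges, Gusfield \cite{gusfield} bounded it by $O(m\sqrt n)$, and Dey \cite{dey} improved this to $O(mn^{1/3})$. Both arguments apply to all matroids, and Eppstein \cite{epp98} showed that Dey's bound is optimal in that generality. For graphs, Eppstein obtained the lower bound $\Omega(m\,\alpha(n))$, where $\alpha$ is the inverse Ackermann function \cite{epp98}, and much later $\Omega(m\log n)$ \cite{epp23}. These results leave open whether the truth is near-linear in $m$.

The \textbf{first} goal of this work is to show that it is not. The \textbf{second} is to transfer this conclusion to dynamic metric spaces.

\paragraph{Contributions.}
\begin{itemize}[leftmargin=*]
\item For all large $n$ and all $n\le m\le\binom n2$, we construct a simple graph with at most $n$ vertices and at most $m$ edges, with affine weights, whose MST changes $\Omega(mn^{1/24})$ times. To our knowledge this is the first lower bound that exceeds $m$ by a power of $n$. See \textbf{Theorem \ref{thm:main}}.
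\item We construct $n$ points moving with constant velocities in $\R^{2n}$ that have $\Omega(n^{2+1/24})$ different Euclidean MSTs. Their vineyard is thus polynomially larger than each of their formigrams. See \textbf{Theorem \ref{thm:dms}}.
\item We obtain graphs of maximum degree three with $\Omega(n^{25/24})$ changes. We also obtain a planar projection of the spanning tree polytope of $K_n$ with $\Omega(n^{2+1/24})$ vertices. See \textbf{Corollary \ref{cor:more}}.
\end{itemize}

Two affine functions cross only once, which makes it hard to reuse an edge. In a covering graph, however, one base edge represents a whole lattice of affine functions. Which of them matters depends on the path by which the edge is reached. We use this to build small graphs, called \emph{gates}, that rewire the sheets of their cover at many prescribed times. From $45$ gates that do so $q$ times, we build one that does so $82q$ times. See \textbf{Theorem \ref{thm:gates}}.

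\paragraph{Other related work.}
For uniform matroids, the analogous question is the planar $k$-set problem. T\'oth \cite{toth} and Nivasch \cite{nivasch} obtained lower bounds there that exceed the linear one by a factor $2^{\Omega(\sqrt{\log k})}$. We borrow their idea of doubling the number of events by cutting a row of corners with an extra line. They pay for new lines at every old event. Here the cover lets a constant number of new base edges serve all old events.

We also use recursive copies of a graph to change coordinates and later to change them back. This resembles the lower bounds of Carstensen \cite{carstensen} and of Mulmuley and Shah \cite{ms} for parametric shortest paths, where weights are added along a path rather than compared. Our covers are derived graphs of voltage graphs \cite{gt}. The passage from sparse to dense graphs follows Eppstein \cite{epp23}.

Agarwal et al.\ \cite{aegh} gave algorithms for maintaining a parametric MST. Katoh, Tokuyama and Iwano \cite{kti} studied MSTs of linearly moving points in fixed dimension. Van Goethem et al.\ \cite{vg} studied trajectory grouping structures with a varying scale.

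\paragraph{Outline.}
Section \ref{sec:prelim} relates formigrams to spanning trees. Section \ref{sec:networks} introduces networks and a rule for gluing them. Section \ref{sec:gates} contains the main construction. Section \ref{sec:cover} turns it into weighted graphs, and Section \ref{sec:dms} turns these into dynamic metric spaces. Section \ref{sec:conclusion} lists open questions. Two routine proofs are in Appendix \ref{sec:details}.

\section{Preliminaries}\label{sec:prelim}

In Section \ref{sec:formi} we define the quantity to be bounded. In Section \ref{sec:count} we explain how to certify that it is large.

\subsection{Formigrams at all scales}\label{sec:formi}

\begin{definition}[Parametric graphs]
A \emph{parametric graph} $G$ is a finite connected graph, possibly with parallel edges, in which each edge $e$ has an affine weight $\ell_e:\R\to\R$. It is \emph{generic} if the weights have distinct slopes and no two different pairs of weights cross at the same time.
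\end{definition}

For $\delta,t\in\R$, let $\theta_\delta(t)$ be the partition of the vertices into the connected components formed by the edges with $\ell_e(t)\le\delta$. The map $\theta_\delta$ is the formigram of $G$ at scale $\delta$, in the sense of \cite{km}.

Let $G$ have $n$ vertices. By Kruskal's algorithm, every MST $T$ at time $t$ satisfies
\[
|\theta_\delta(t)|=n-\#\{e\in T:\ell_e(t)\le\delta\}\qquad\text{for all }\delta .
\]
Thus the jumps of $\delta\mapsto|\theta_\delta(t)|$, counted with multiplicity, are located at the weights of $T$. These \emph{merge heights} are the finite death times in the $0$-th persistence diagram at time $t$. The \emph{vineyard} is the subset of the $(t,\delta)$-plane that they trace out.

\begin{definition}[Complexity]
Let $\tp_G(t)$ be the sum of the merge heights at time $t$. Equivalently,
\[
\tp_G(t)=\min_{T}\sum_{e\in T}\ell_e(t),
\]
where $T$ ranges over the spanning trees. This function is concave and piecewise linear. The \emph{complexity} $\chi(G)$ is its number of breakpoints.
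\end{definition}

Note that $\chi(G)$ depends only on the family of formigrams $(\theta_\delta)_{\delta\in\R}$.

\subsection{Counting exchanges}\label{sec:count}

\begin{lemma}\label{lem:generic}
\begin{enumerate}[label=(\roman*)]
\item If $G$ is generic, its MST changes exactly at the breakpoints of $\tp_G$. At each of them, one edge is exchanged for another.
\item Every parametric graph $G$ has arbitrarily small generic perturbations $G'$ with $\chi(G')\ge\chi(G)$.
\end{enumerate}
\end{lemma}

We prove this lemma in Appendix \ref{app:generic}. It implies that a generic $G$ has $\chi(G)+1$ different MSTs, and that its vineyard consists of $n-1+\chi(G)$ maximal segments.

\begin{definition}[Witnesses]
A \emph{witness} is a triple $(e,s,s')$ with $s<s'$ such that $e$ is the strictly lightest edge of some cut at time $s$, and the strictly heaviest edge of some cycle at time $s'$.
\end{definition}

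\begin{lemma}\label{lem:witness}
Suppose that $G$ has $q$ witnesses, and that those with the same edge have pairwise disjoint intervals $[s,s']$. Then $\chi(G')\ge q$ for every sufficiently small generic perturbation $G'$ of $G$.
\end{lemma}

\begin{proof}
The witnesses are given by finitely many strict inequalities, so they persist in $G'$. For a witness $(e,s,s')$, the edge $e$ lies in every MST near time $s$ and in no MST near time $s'$. Hence it leaves the tree at some exchange in $(s,s')$. Only one edge leaves at each exchange, so different witnesses give different exchanges.
\end{proof}

\begin{remark}[Padding]\label{rem:padding}
Fix a bounded open interval containing all breakpoints of $\tp_G$. Each of the following operations changes $\tp_G$ by a constant on this interval, and so does not decrease $\chi(G)$.
\begin{enumerate}[label=(\roman*)]
\item Add vertices and edges, keeping the graph connected, and give the new edges a sufficiently large constant weight.
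\item Replace a vertex by a path whose edges have a sufficiently negative constant weight, and distribute the old incident edges along the path.
\end{enumerate}
\end{remark}

\section{Networks and their gluing}\label{sec:networks}

In this section we set up a language for the connected components of a covering graph that refers only to its base. Let $\Aff\cong\Z^2$ be the additive group of affine functions $\gamma(t)=\alpha t+\beta$ with $\alpha,\beta\in\Z$. We write $\gamma'$ for the slope $\alpha$.

\subsection{Signals and open walks}

\begin{definition}[Networks]
A \emph{network} is a finite connected loopless multigraph with two distinct \emph{terminals} $\tin$ and $\tout$. Each edge is of one of two kinds:
\begin{enumerate}[label=(\roman*)]
\item a \emph{test}, which carries a real affine function $\ell$, its \emph{threshold};
\item a \emph{shift}, which is oriented and carries a label $g\in\Aff$.
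\end{enumerate}
\end{definition}

The \emph{displacement} of a walk is the sum of the labels of its shifts, where a shift traversed backward contributes $-g$. Fix a time $t$, and suppose that a walk starts with a \emph{signal} $y\in\R$. After an initial segment of displacement $\gamma$, the signal is $y+\gamma(t)$. The walk is \emph{open} if, at each test that it traverses, the signal is strictly greater than $\ell(t)$. The reverse of an open walk, started with the final signal, is again open.

An \emph{excursion} is a nonempty walk that starts and ends at terminals and meets no terminal in between. It is \emph{trivial} if it ends where it starts and has displacement $0$. A \emph{$D$-crossing} is an excursion from $\tin$ to $\tout$ of displacement $D\in\Aff$, or the reverse of such an excursion.

\begin{definition}\label{def:shut}
Fix a time $t$ and a network $\N$.
\begin{enumerate}[label=(\roman*)]
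\item $\N$ is \emph{shut at $(y,y')$} if every open excursion that starts at $\tin$ with signal $y$, or at $\tout$ with signal $y'$, is trivial.
\item $\N$ \emph{transmits $D$ at $y$} if every open excursion that starts at $\tin$ with signal $y$, or at $\tout$ with signal $y+D(t)$, is trivial or a $D$-crossing, and at least one of them is a $D$-crossing.
\item $\N$ is a \emph{$(T,D,U)$-link} if, for every $y\le U$, it transmits $D$ at $y$ when $y>T$ and is shut at $(y,y+D(t))$ when $y\le T$.
\end{enumerate}
\end{definition}

In other words, for signals up to $U$, a link behaves like a single edge with threshold $T$ and label $D$. A single test is an $(\ell(t),0,\infty)$-link. A single shift, oriented from $\tin$ to $\tout$, is a $(-\infty,g,\infty)$-link.

\begin{remark}\label{rem:shut}
Being shut is the conjunction of one condition at $\tin$ and one at $\tout$. Hence a $(T,D,U)$-link with $T\le U$ is shut at $(y,y')$ whenever $y\le T$ and $y'-D(t)\le T$.
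\end{remark}

\subsection{Gluing}

Suppose that $\N$ is assembled from networks, called \emph{parts}, by attaching the two terminals of each part to two distinct vertices of a set of \emph{junctions}. The parts are otherwise disjoint, and the terminals of $\N$ are junctions.

\begin{lemma}[Gluing]\label{lem:glue}
Fix $t$ and $y$. Assign to each junction $j$ an element $\varphi_j\in\Aff$, with $\varphi_{\tin}=0$, and put $y_j:=y+\varphi_j(t)$. Assume that each part, going from $j$ to $k$, either transmits $\varphi_k-\varphi_j$ at $y_j$ or is shut at $(y_j,y_k)$. If the transmitting parts connect $\tin$ to $\tout$, then $\N$ transmits $\varphi_{\tout}$ at $y$. Otherwise $\N$ is shut at $(y,y_{\tout})$.
\end{lemma}

\begin{proof}
Take an open excursion that starts at a terminal $j_0$ with signal $y_{j_0}$. Cut it at its visits to junctions, which gives a sequence of excursions of parts. By induction along this sequence, the walk arrives at each junction $j$ with displacement $\varphi_j-\varphi_{j_0}$, and hence with signal $y_j$. Moreover, it moves between different junctions only through transmitting parts. So it is trivial or a $\varphi_{\tout}$-crossing, and the latter requires that the transmitting parts connect $\tin$ to $\tout$. Conversely, given a simple path of transmitting parts from $\tin$ to $\tout$, concatenating their open crossings gives an open crossing of $\N$.
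\end{proof}

Taking the $\varphi_j$ to be partial sums gives the following.

\begin{corollary}[Series composition]\label{cor:series}
At time $t$, a series composition of $(T_i,D_i,U_i)$-links, $i=1,\dots,r$, is a $(T,D,U)$-link, where
\[
T=\max_i\Big(T_i-\sum_{j<i}D_j(t)\Big),\qquad D=\sum_iD_i,\qquad U=\min_i\Big(U_i-\sum_{j<i}D_j(t)\Big).
\]
\end{corollary}

\section{Gates with many anchors}\label{sec:gates}

In Section \ref{sec:gatedef} we define gates and state the main technical result. Section \ref{sec:construction} describes the recursion, and Sections \ref{sec:branches} and \ref{sec:proofgates} verify it.

\subsection{Gates}\label{sec:gatedef}

A triple of integers $(S,A,B)$ is \emph{admissible} if $S\ge1$ and $|A|,|B|\le S/2$.

\begin{definition}[Gates]\label{def:gate}
Let $(S,A,B)$ be admissible, let $\A\subset\R$ be a finite set of \emph{anchors}, and let $w>0$. A network is an \emph{$(S,A,B)$-gate on $(\A,w)$} if, for every $a\in\A$ and every time $t=a+x$ with $|x|\le w$, it is a
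\[
\big(\,S|x|-Ax,\ \ (A+B)(\,\cdot-a),\ \ Sw-Ax\,\big)\text{-link}.
\]
\end{definition}

For an input signal $y$, we call $z:=y+Ax$ the \emph{inner signal}. As long as $z\le Sw$, the gate lets the signal through exactly when $z>S|x|$, and it then outputs $z+Bx$. The essential feature is that the displacement depends on the anchor $a$, although the network is fixed.

\begin{example}\label{ex:base}
Consider the path consisting of a shift $At$, a test $St$, a test $-St$, and a shift $Bt$. By Corollary \ref{cor:series}, it is an $(S,A,B)$-gate on $(\{0\},w)$ for every $w$.
\end{example}

To \emph{translate} a network by $s\in\Z$ means to replace each threshold and each label $f$ by $f(\cdot-s)$. This turns a gate on $(\A,w)$ into a gate on $(\A+s,w)$.

Fix $d\ge0$, and let $w_i:=2\cdot324^{\,d-i}$ for $0\le i\le d$. For $\gamma\in\Aff$, put
\[
\|\gamma\|_t:=\max\{|\gamma'|,\ |\gamma(t)|/w_0\}.
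\]
The \emph{reach} of a walk at time $t$ is the maximum of $\|\gamma\|_t$ over the displacements $\gamma$ of its initial segments. It is unchanged when the network and the time are translated together. We will use it to decide how much of the cover to keep.

\begin{theorem}\label{thm:gates}
For each $0\le i\le d$ there is a set $\A_i$ of $82^i$ anchors whose windows $[a-w_i,a+w_i]$ are pairwise disjoint and contained in $[-w_0,w_0]$, with the following property. For every admissible $(S,A,B)$, there is an $(S,A,B)$-gate $\N_i(S,A,B)$ on $(\A_i,w_i)$ such that:
\begin{enumerate}[label=(\roman*)]
\item it has at most $8\cdot45^i-4$ edges;
\item whenever it transmits at a time and a signal covered by Definition \ref{def:gate}, it has an open crossing from $\tin$ to $\tout$ of reach at most $(8\cdot11^i-7)S$.
\end{enumerate}
\end{theorem}

For $i=0$ we take $\A_0=\{0\}$ and the gate of Example \ref{ex:base}. The rest of this section is the inductive step.

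\subsection{The recursive construction}\label{sec:construction}

We first describe the idea. Near an anchor, the threshold of a gate has the shape of a V. Place one constant test before the gate and another after it. Since the gate changes the slope of the signal, these tests contribute two more lines, with different intermediate slopes. The result is a convex chain with four sides, whose left and right corners can be positioned independently. The same two tests do this at every anchor.

We put $41$ slightly different copies of this arrangement in parallel, obtaining two rows of $41$ corners near each old anchor. Two further gates tilt the signal so that it runs along the left row or the right row, and two more undo the tilt. Each of the $82$ corners then acts as the V of a new anchor.

Now fix $i<d$ and an admissible triple $(S,A,B)$. Put
\[
w:=w_{i+1},\qquad R:=81w,\qquad \xi:=\tfrac32R,\qquad h:=11SR,\qquad \V:=\{4kw:k\in\Z,\ |k|\le20\}.
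\]
Then $w_i=4R$, and $\xi$ is an integer because $w$ is even. Define
\[
\A_{i+1}:=\{a+\sigma\xi+v:\ a\in\A_i,\ \sigma\in\{\pm1\},\ v\in\V\}.
\]
The new windows belonging to $(a,\sigma)$ are pairwise disjoint and lie within distance $R$ of $a+\sigma\xi$. Since $R<\xi$ and $\xi+R\le w_i$, the set $\A_{i+1}$ has the required properties.

For $\rho\in\{\pm1\}$, define the affine functions
\begin{equation}\label{eq:PQ}
\begin{aligned}
P_\rho(x)&:=A(x-\rho\xi)+S(3\rho x+\xi)-2Sx,\\
Q_\rho(x)&:=B(x-\rho\xi)-S(3\rho x+\xi)-2Sx.
\end{aligned}
\end{equation}
Their slopes $P_\rho'$ and $Q_\rho'$ are integers of absolute value at most $11S/2$. Also, $P_\rho(\rho\xi)=(4-2\rho)S\xi$ and $Q_\rho(\rho\xi)=-(4+2\rho)S\xi$.

We use three kinds of \emph{branches}. Each is the series composition of the listed pieces. All new shifts point forward, and all new labels and thresholds are \emph{constant} functions.
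\begin{itemize}[leftmargin=*]
\item The \emph{entry branch} $E_\rho$, for $\rho=\pm1$, consists of
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item a shift $h$;
\item the gate $\N_i(11S,0,P'_\rho)$, translated by $\rho\xi$;
\item a shift $P_\rho(\rho\xi)-h$.
\end{enumerate}
\item The \emph{middle branch} $M_u$, for $u\in\V$, consists of
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item a shift $(S/2-A)u$;
\item a test $2S\xi+3Su/2$;
\item the gate $\N_i(4S,2S,2S)$, translated by $u/4$;
\item a test $2S\xi-3Su/2$;
\item a shift $(S/2-B)u$.
\end{enumerate}
\item The \emph{exit branch} $F_\rho$, for $\rho=\pm1$, consists of
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item a shift $Q_\rho(\rho\xi)+h$;
\item the gate $\N_i(11S,Q'_\rho,0)$, translated by $\rho\xi$;
\item a shift $-h$.
\end{enumerate}
\end{itemize}
All these triples are admissible, and all new labels and translations are integers. The network $\N_{i+1}(S,A,B)$ has four junctions $\tin,j_1,j_2,\tout$. Branches of the same kind are attached in parallel:
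\[
\tin\ \xrightarrow{\ \ E_{+1},\ E_{-1}\ \ }\ j_1\ \xrightarrow{\ \ M_u\ \ (u\in\V)\ \ }\ j_2\ \xrightarrow{\ \ F_{+1},\ F_{-1}\ \ }\ \tout .
\]

\subsection{The branches are links}\label{sec:branches}

Fix $a\in\A_i$, $\sigma\in\{\pm1\}$, and a time $t=a+x$ with $|x-\sigma\xi|\le R$. Thus
\begin{equation}\label{eq:range}
R/2\le\sigma x\le 5R/2 .
\end{equation}
Put
\[
\tau_\rho:=11S\big(|x-\rho\xi|-R\big),\qquad y_*:=S(3\sigma x+\xi)-2Sx,\qquad X_u:=x-\sigma\xi-u .
\]

\begin{lemma}\label{lem:branches}
At time $t$, the following hold for all $\rho\in\{\pm1\}$ and $u\in\V$.
\begin{enumerate}[label=(\roman*)]
\item $E_\rho$ is a $\big(\tau_\rho,\ P_\rho(\cdot-a),\ 33SR\big)$-link.
\item $F_\rho$ is a $\big(\tau_\rho-Q_\rho(x),\ Q_\rho(\cdot-a),\ 33SR-Q_\rho(x)\big)$-link.
\item $M_u$ is a $\big(y_*+Au+S|X_u|,\ D_u,\ y_*+Au+7SR\big)$-link, where $D_u:=4S(\cdot-a)-(A+B)u$.
\end{enumerate}
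Each of these links satisfies $T\le U$.
\end{lemma}

\begin{proof}
By \eqref{eq:range}, both $|x-\rho\xi|$ and $|x-u/4|$ are at most $4R=w_i$. So the induction hypothesis applies to all $45$ old gates, and we may use Corollary \ref{cor:series}. Let $y$ be the signal entering the branch.

In $E_\rho$, the inner signal of the old gate is $y+h$. In $F_\rho$ it is
\[
y+Q_\rho(\rho\xi)+h+Q'_\rho\cdot(x-\rho\xi)=y+Q_\rho(x)+h .
\]
In both cases the inner signal must exceed $11S|x-\rho\xi|$, and it is allowed to be as large as $11Sw_i=33SR+h$. Adding up the displacements gives $P_\rho(\cdot-a)$ and $Q_\rho(\cdot-a)$, respectively. This proves (i) and (ii). Moreover $\tau_\rho\le33SR$.

In $M_u$, the inner signal of the old gate is
\[
z:=y+(S/2-A)u+2S(x-u/4)=y+2Sx-Au .
\]
The first test sees the signal $z-2Sx+Su/2$, and the second sees $z+2Sx-Su/2$. Together they require $z>2S\xi+S|2x+u|$. The old gate requires $z>S|4x-u|$.

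By \eqref{eq:range} we have $2\sigma x\ge R>|u|$. Hence $2x+u$ and $4x-u$ both have sign $\sigma$. Now
\[
\sigma(4x-u)=(3\sigma x+\xi)+\sigma X_u,\qquad 2\xi+\sigma(2x+u)=(3\sigma x+\xi)-\sigma X_u .
\]
So the three requirements amount to $z-S(3\sigma x+\xi)>S|X_u|$, that is, to $y-y_*-Au>S|X_u|$.

The old gate allows $z\le4Sw_i=16SR$. Since $S(3\sigma x+\xi)\le9SR$, this holds whenever $y-y_*-Au\le7SR$. The total displacement is
\[
(S-A-B)u+4S(\cdot-a-u/4)=D_u .
\]
Finally, $|X_u|\le2R$ gives $T\le U$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gates}}\label{sec:proofgates}

Fix a new anchor $a'=a+\sigma\xi+v$ and a time $t=a'+X$ with $|X|\le w$. Then $x:=t-a$ satisfies $|x-\sigma\xi|\le R$, so Lemma \ref{lem:branches} applies, and $X=X_v$. Fix an input signal $y_0=Z-AX$ with $Z\le Sw$.

We must show that $\N_{i+1}(S,A,B)$ transmits $(A+B)(\cdot-a')$ at $y_0$ if $Z>S|X|$, and that otherwise it is shut at $(y_0,y_0+(A+B)X)$. We apply Lemma \ref{lem:glue} with
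\[
\varphi_{\tin}=0,\qquad \varphi_{j_1}=P_\sigma(\cdot-a),\qquad \varphi_{j_2}=\varphi_{j_1}+D_v,\qquad \varphi_{\tout}=\varphi_{j_2}+Q_\sigma(\cdot-a).
\]
By \eqref{eq:PQ}, $\varphi_{\tout}=(A+B)(\cdot-a')$. The signals at the four junctions are
\[
y_0=Z-AX,\qquad y_1=y_*+Av+Z,\qquad y_2=y_1+D_v(t),\qquad y_3=y_2+Q_\sigma(x)=Z+BX .
\]
Note that $y_0,y_3\le\frac32Sw\le SR$.

\paragraph{The branches $E_\sigma$, $M_v$, $F_\sigma$.}
Their displacements are the prescribed differences of the $\varphi_j$. Their input signals $y_0,y_1,y_2$ are at most the corresponding bounds $U$ of Lemma \ref{lem:branches}. So each of them either transmits or is shut, as Lemma \ref{lem:glue} requires.

The branch $M_v$ transmits if and only if $Z>S|X|$. In that case $y_0>0$ and $y_3>0$, because $|A|,|B|\le S$. Since $\tau_\sigma\le0$, the branches $E_\sigma$ and $F_\sigma$ then transmit as well.

\paragraph{The branches $M_u$ with $u\ne v$.}
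Let $\Delta:=|u-v|\ge4w$. We have
\[
y_1-(y_*+Au)=Z+A(v-u),\qquad \big(y_2-D_u(t)\big)-(y_*+Au)=Z+B(u-v).
\]
Both quantities are at most
\[
Sw+S\Delta/2\le S(\Delta-w)\le S|X_u| .
\]
By Remark \ref{rem:shut}, $M_u$ is shut at $(y_1,y_2)$.

\paragraph{The branches $E_{-\sigma}$ and $F_{-\sigma}$.}
By \eqref{eq:range}, $\tau_{-\sigma}=11S(\sigma x+R/2)$. In particular $y_0,y_3\le\tau_{-\sigma}$. By \eqref{eq:PQ},
\[
y_1-P_{-\sigma}(x)=y_0+6S\sigma x-2A\sigma\xi,\qquad
y_2+Q_{-\sigma}(x)=y_3+6S\sigma x+2B\sigma\xi .
\]
Both quantities are at most $SR+6S\sigma x+\frac32SR\le\tau_{-\sigma}$. By Remark \ref{rem:shut}, $E_{-\sigma}$ is shut at $(y_0,y_1)$ and $F_{-\sigma}$ is shut at $(y_2,y_3)$.

\medskip
Thus the transmitting branches connect $\tin$ to $\tout$ if and only if $Z>S|X|$. By Lemma \ref{lem:glue}, $\N_{i+1}(S,A,B)$ is an $(S,A,B)$-gate on $(\A_{i+1},w)$.

\paragraph{Size.}
The network consists of $2+41+2=45$ old gates and $4+164+4=172$ further edges. Item (i) follows from
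\[
45(8\cdot45^i-4)+172\le8\cdot45^{i+1}-4 .
\]

\paragraph{Reach.}
When the gate transmits, we form a crossing of $E_\sigma$, $M_v$ and $F_\sigma$ from eight single edges and three crossings of old gates, the latter chosen by induction. Each new label is a constant of absolute value at most $11SR\le3Sw_0$. Each of the three old crossings has a displacement of slope at most $11S/2$ in absolute value, which vanishes within distance $w_i\le w_0$ of $t$. So each of these eleven pieces has a displacement $\gamma$ with $\|\gamma\|_t\le6S$.

An initial segment consists of complete pieces, followed possibly by an initial segment of one old crossing. The old gates have first parameter at most $11S$. Hence the reach is at most
\[
66S+(8\cdot11^i-7)\cdot11S\le(8\cdot11^{i+1}-7)S .
\]
This proves (ii) and completes the induction. \qed

\section{From gates to parametric graphs}\label{sec:cover}

In Section \ref{sec:sparse} we pass to a finite piece of the cover of a gate. In Section \ref{sec:dense} we extend the resulting bound to all edge densities.

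\subsection{A finite piece of the cover}\label{sec:sparse}

\begin{theorem}\label{thm:sparse}
For all sufficiently large $N$, there is a parametric graph $H$ with $N$ edges and $\chi(H)=\Omega(N^{25/24})$.
\end{theorem}

\begin{proof}
Fix $d$, and let $\N:=\N_d(2,0,1)$. Recall that $w_d=2$. For each $a\in\A_d$, at the two times $a\pm\frac12$, the network $\N$ is a $(1,D_a,4)$-link, where $D_a(t):=t-a$.

Put $r:=16\cdot11^d$ and
\[
\Gamma_0:=\{\alpha t+\beta\in\Aff:\ |\alpha|\le r,\ |\beta|\le2rw_0\},\qquad \Gamma:=\Gamma_0+\Gamma_0 .
\]
Then $|\Gamma|\le4|\Gamma_0|$ and $|\Gamma_0|=\Theta\big((11^2\cdot324)^d\big)$. If $|t|\le w_0$ and $\|\gamma\|_t\le r$, then $\gamma\in\Gamma_0$. So the displacements of all initial segments of the crossings in Theorem \ref{thm:gates} (ii) lie in $\Gamma_0$.

\paragraph{The graph.}
Let $C$ be a constant larger than $5+|\gamma(t)|$ for all $\gamma\in\Gamma$ and $|t|\le w_0$. The vertices of $H$ are a root $o$ and all pairs $(p,\gamma)$, where $p$ is a vertex of $\N$ and $\gamma\in\Gamma$. For each $\gamma\in\Gamma$ we include the following edges.
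\begin{enumerate}[label=(\arabic*)]
\item For each test $pq$ with threshold $\ell$, an edge from $(p,\gamma)$ to $(q,\gamma)$ of weight $\ell-\gamma$.
\item For each shift $p\to q$ with label $g$ such that $\gamma+g\in\Gamma$, an edge from $(p,\gamma)$ to $(q,\gamma+g)$ of weight $-C$.
\item An edge $e_\gamma$ from $(\tin,\gamma)$ to $o$ and an edge $f_\gamma$ from $(\tout,\gamma)$ to $o$, both of weight $2-\gamma$.
\end{enumerate}
Finally, we add a minimal set of edges of weight $C$ to make $H$ connected. The total number of edges is $O(45^d|\Gamma_0|)$.

Fix $|t|\le w_0$, $\gamma\in\Gamma_0$ and $y\in[0,4]$. Call an edge \emph{$y$-light} if its weight at time $t$ is less than $y-\gamma(t)$. All edges of type (2) are $y$-light, and no edge of weight $C$ is. The copy at $\gamma+\eta$ of a test with threshold $\ell$ is $y$-light if and only if $y+\eta(t)>\ell(t)$.

It follows that a $y$-light walk in $H-o$ from $(\tin,\gamma)$ to $(p,\gamma+\eta)$ projects to a walk in $\N$ of displacement $\eta$ that is open for the starting signal $y$. Conversely, such an open walk lifts to a $y$-light walk from $(\tin,\gamma)$, provided that the displacements of its initial segments lie in $\Gamma_0$.

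\paragraph{The witnesses.}
We claim that $(e_\gamma,\,a-\frac12,\,a+\frac12)$ is a witness for all $\gamma\in\Gamma_0$ and $a\in\A_d$.

First let $t=a-\frac12$. Let $Y$ be the set of vertices that can be reached from $(\tin,\gamma)$ by $4$-light walks in $H-o$. The network $\N$ transmits $D_a$ at the signal $4$. By cutting open walks into excursions, we see that $Y$ contains no copy of a terminal other than $(\tin,\gamma)$ and possibly $(\tout,\gamma+D_a)$. Therefore the edges leaving $Y$ are:
\begin{itemize}
\item $e_\gamma$, of weight $2-\gamma(t)$;
\item possibly $f_{\gamma+D_a}$, of weight $\frac52-\gamma(t)$;
\item edges of weight at least $4-\gamma(t)$.
\end{itemize}
So $e_\gamma$ is the strictly lightest edge of this cut.

Now let $t=a+\frac12$. The network $\N$ transmits $D_a$ at the signal $\frac54$. The crossing from Theorem \ref{thm:gates} (ii) lifts to $H$. Hence $H-o$ contains a path from $(\tin,\gamma)$ to $(\tout,\gamma+D_a)$ whose weights are less than $\frac54-\gamma(t)$. The edge $f_{\gamma+D_a}$ now has weight $\frac32-\gamma(t)$. Together with $e_\gamma$, these edges form a cycle on which $e_\gamma$ is strictly heaviest. This proves the claim.

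\paragraph{The count.}
The windows of different anchors are disjoint. By Lemma \ref{lem:witness}, after a perturbation we have $\chi(H)\ge82^d|\Gamma_0|$. Put $\Lambda:=45\cdot11^2\cdot324=1\,764\,180$. Then $H$ has $O(\Lambda^d)$ edges, and
\[
\chi(H)=\Omega\big((82/45)^d\Lambda^d\big).
\]
Since $(82/45)^{24}>1.79\cdot10^6>\Lambda$, we obtain $\chi(H)=\Omega(\Lambda^{25d/24})$. Given $N$, choose the largest $d$ for which the $O(\Lambda^d)$ bound on the number of edges is at most $N$. Then pad $H$ to exactly $N$ edges by Remark \ref{rem:padding} (i).
\end{proof}

\subsection{All edge densities}\label{sec:dense}

The next lemma is a version of the packing argument in \cite{epp23}. We prove it in Appendix \ref{app:packing}.

\begin{lemma}\label{lem:packing}
Let $H$ be a parametric graph with $N$ edges, and let $1\le k\le N$. There is a simple parametric graph $G$ with at most $4N+1$ vertices and $2N(k+1)$ edges such that $\chi(G)\ge k\,\chi(H)$.
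\end{lemma}

\begin{theorem}[Polynomial lower bound]\label{thm:main}
There is a constant $c>0$ such that the following holds for all sufficiently large $n$ and all $n\le m\le\binom n2$. There is a simple generic parametric graph $G$, with at most $n$ vertices and at most $m$ edges, such that
\[
\chi(G)\ \ge\ c\,m\,n^{1/24}.
\]
In particular, $G$ has more than $c\,m\,n^{1/24}$ different minimum spanning trees.
\end{theorem}

\begin{proof}
Let $N:=\lfloor n/5\rfloor$ and $k:=\min\{N,\lfloor m/(2N)\rfloor-1\}$. Since $5N\le m\le n^2$, we have $k\ge1$ and $k=\Omega(m/n)$. Apply Lemma \ref{lem:packing} to the graph of Theorem \ref{thm:sparse}. The result has at most $n$ vertices and at most $m$ edges, and its complexity is $\Omega\big((m/n)\,n^{25/24}\big)$. Make it generic by Lemma \ref{lem:generic} (ii).
\end{proof}

\begin{corollary}\label{cor:more}
For all sufficiently large $n$, the following hold.
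\begin{enumerate}[label=(\roman*)]
\item Some simple parametric graph of maximum degree at most three, with at most $n$ vertices, has complexity $\Omega(n^{25/24})$.
\item The complete graph $K_n$ has generic affine weights of complexity $\Omega(n^{2+1/24})$.
\item The spanning tree polytope of $K_n$ has a two-dimensional projection with $\Omega(n^{2+1/24})$ vertices.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), take the graph of Theorem \ref{thm:sparse} with $N=\lfloor n/2\rfloor$. Using Remark \ref{rem:padding} (ii), replace each vertex by a path with one vertex for each incident edge. For (ii), take $m=\binom n2$ in Theorem \ref{thm:main}, complete the graph by Remark \ref{rem:padding} (i), and perturb. For (iii), project each spanning tree to the slope and intercept of its total weight in (ii). Different linear pieces of $\tp_G$ give different vertices of the image.
\end{proof}

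\section{Analysis of dynamic metric spaces}\label{sec:dms}

In this section we realize our examples by moving points. Consider trajectories $p_j+tv_j$, $j=1,\dots,n$, in a Euclidean space. They form a tame dynamic metric space in the sense of \cite{km}, provided that they are distinct. Using the distances as edge weights on $K_n$, we define formigrams, merge heights and the vineyard as in Section \ref{sec:formi}. Each squared distance is a polynomial of degree at most two in $t$. Hence the formigram at any fixed scale has at most $n(n-1)$ critical times.

\begin{theorem}\label{thm:dms}
For all sufficiently large $n$, there are $n$ points moving with constant velocities in $\R^{2n}$ that have $\Omega(n^{2+1/24})$ different Euclidean minimum spanning trees. Moreover, the sum of their merge heights fails to be differentiable at $\Omega(n^{2+1/24})$ times.
\end{theorem}

\begin{proof}
Let $\ell_{jk}(t)=\alpha_{jk}t+\beta_{jk}$ be the weights of Corollary \ref{cor:more} (ii). For $\kappa>0$, prescribe the inner products
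\[
\langle p_j,p_j\rangle=\langle v_j,v_j\rangle=1,\qquad \langle p_j,v_j\rangle=0,
\]
and, for $j\neq k$,
\[
\langle p_j,p_k\rangle=-\frac{\kappa\beta_{jk}}2,\qquad \langle p_j,v_k\rangle=-\frac{\kappa\alpha_{jk}}4,\qquad \langle v_j,v_k\rangle=0 .
\]
For small $\kappa$, this symmetric $2n\times2n$ matrix is close to the identity. It is therefore the Gram matrix of linearly independent vectors in $\R^{2n}$. In particular, no two points ever collide. Expanding gives
\[
\|(p_j+tv_j)-(p_k+tv_k)\|^2=2+2t^2+\kappa\,\ell_{jk}(t).
\]
So at each time the distances are ordered as the weights are, and the two have the same MSTs.

Suppose that an edge $e$ is exchanged for $f$ at time $t$, when both have length $L>0$. Then the derivative of the sum of the merge heights jumps by $\kappa(\ell_f'-\ell_e')/(2L)$, which is nonzero by genericity.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that following the clusters of a dynamic network at all scales can be polynomially more expensive than following them at one scale. Together with Dey's theorem, our result places the worst-case number of parametric minimum spanning trees between $\Omega(mn^{1/24})$ and $O(mn^{1/3})$. Several questions remain.
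\begin{enumerate}[label=(\roman*)]
\item We do not determine the correct exponent. The value $1/24$ is not optimized, but we do not see how to reach $1/3$ by this method.
\item Our gates are series-parallel, but their covers need not be planar. Is there a polynomial lower bound for planar graphs, or for graphs of bounded treewidth?
\item Theorem \ref{thm:dms} uses dimension $2n$. It says nothing about linearly moving points in a fixed dimension.
\item Rewiring the sheets of a cover has no evident analogue for uniform matroids. We therefore obtain no new bound for $k$-sets.
\end{enumerate}

\appendix
\section{Details and Proofs}\label{sec:details}

\subsection{Proof of Lemma \ref{lem:generic}}\label{app:generic}

(i) Away from crossing times, the weights are distinct and the MST is unique. An edge belongs to it if and only if its endpoints are not connected by lighter edges. At a crossing time, two edges $e$ and $f$ that are adjacent in the order of weights change places. Every other edge keeps its set of lighter edges, and hence its status. The size of the tree is constant. So either the tree is unchanged, or one of $e,f$ replaces the other. In the second case the slope of $\tp_G$ changes by $\pm(\ell'_e-\ell'_f)\ne0$, and in the first it does not change.

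(ii) The non-generic coefficient vectors lie in finitely many proper algebraic sets, so the generic ones are dense. Let $g_0,\dots,g_\chi$ be the affine pieces of $\tp_G$, and choose a time $t_j$ in the interior of the $j$-th piece. Every tree that is optimal at $t_j$ has total weight function $g_j$. After a sufficiently small perturbation, every tree that is optimal at $t_j$ was optimal there before. So a piece of $\tp_{G'}$ containing $t_j$ has coefficients close to those of $g_j$. These $\chi+1$ pieces are distinct. \qed

\subsection{Proof of Lemma \ref{lem:packing}}\label{app:packing}

Index the edges of $H$ by $i\in\Z/N\Z$. Let the $i$-th edge join $p_i$ and $q_i$ and have weight $\ell_i$. Choose $L$ so that all breakpoints of $\tp_H$ lie in $(-L/4,L/4)$. Choose $C_0$ larger than every $|\ell_i|$ on $[-L/4,L/4]$.

For $1\le j\le k$, put $\psi_j(t):=j^2L-2jt$ and $I_j:=[jL-L/4,\,jL+L/4]$. For $t\in I_j$ and $j'\neq j$,
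\[
\psi_{j'}(t)-\psi_j(t)=(j'-j)^2L-2(j'-j)(t-jL)\ge L/2 .
\]

The graph $G$ has the vertices of $H$, of which there are at most $N+1$, and three new vertices $a_i,b_i,c_i$ for each $i$. For each $i$ it has the following edges:
\begin{itemize}
\item \emph{permanent} edges $p_ia_i$ and $q_ic_i$, of constant weight $-C_2$;
\item for each $1\le j\le k$, two edges \emph{of layer $j$}, namely $a_ib_{i+j}$ of weight $\ell_i(t-jL)+C_1\psi_j(t)$, and $b_{i+j}c_i$ of weight $-C_0+C_1\psi_j(t)$.
\end{itemize}
Since $k\le N$, the graph is simple. It has $2N(k+1)$ edges. Choose $C_1$ so large that, throughout each $I_j$, every edge of layer $j$ is lighter than every edge of another layer. Then choose $C_2$ so large that the permanent edges are the lightest throughout all $I_j$.

The permanent edges and the edges of layer $j$ form a subdivision of $H$ that spans $G$. For $t\in I_j$, Kruskal's algorithm first takes all permanent edges, and then all edges $b_{i+j}c_i$. It finishes with the edges $a_ib_{i+j}$ corresponding to an MST of $H$ at time $t-jL$. Hence, on $I_j$, the function $\tp_G$ differs from $\tp_H(\cdot-jL)$ by an affine function. Each of the $k$ disjoint intervals $I_j$ therefore contains $\chi(H)$ breakpoints. \qed

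\end{document}
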